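\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{nota}[theo]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\di}{div}
\def\eps{\varepsilon}
\def\na{\nabla}
\def\p{\partial}
\def\Rr{\mathbb{R}}
\def\Dd{\mathbb{D}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\fm{\mathfrak{m}}
\def\fd{\mathfrak{d}}
\def\sa{\mathsf{a}}
\def\sfb{\mathsf{b}}
\def\jt{\langle t\rangle}
\def\wt{\widetilde}

\title[Slowly traveling menisci for Navier--Stokes flow]{Slowly traveling menisci for Navier--Stokes flow:\\ existence, uniqueness and the Landau--Levich--Bretherton law}
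\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A meniscus that travels through a viscous liquid in a vertical channel or circular tube leaves a film on the wall. Formal arguments of Landau, Levich, Derjaguin and Bretherton predict that the thickness of this film is proportional to the power $2/3$ of the speed. We prove this prediction for the free boundary Navier--Stokes equations. For every sufficiently small speed we construct a traveling meniscus, show that it is unique in a class of symmetric solutions described by scale-invariant bounds, and determine the thickness of its film, including the constant. The results hold in two and three dimensions, with inertia, and for any strength of gravity.
\end{abstract}

\maketitle

\section{Introduction}

In 1942 Landau and Levich \cite{LL} computed the thickness of the film that a plate drags out of a bath of viscous liquid. They joined a static meniscus to a flat film through a short layer described by the lubrication approximation, and found a thickness proportional to the power $2/3$ of the speed. Derjaguin \cite{Der} obtained this law for the film left on the wall of a draining vessel, and Bretherton \cite{Bre} for the film left by a long bubble in a tube. The argument has since been developed into matched asymptotic expansions \cite{Wil,PH} and tested numerically \cite{RS}. It underlies the theory of coating flows; see the survey \cite{Que}.

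This paper asks whether the equations of motion really have such a solution. Three lines of rigorous work come close to the question. Steady viscous flows near capillary equilibria were constructed by Pukhnachev \cite{Puk}, Sattinger \cite{Sat} and Solonnikov \cite{Sol}, in situations where no film is deposited. The lubrication approximation was justified for free surface Stokes flow in \cite{GP} and for Darcy flow in \cite{GO,KM}, for fluid domains that are thin everywhere. Finally, the theory of viscous traveling waves begun by Leoni and Tice \cite{LT} now includes {\it large} waves, first for Darcy flow \cite{Ng,BN,NS} and recently for the Navier--Stokes equations \cite{BaN}. These waves are graphs over a bottom, and they do not have a film whose thickness is selected by the speed. To our knowledge, the following two problems have remained open, even for Stokes flow.

(I) Existence of a traveling meniscus that deposits a film.

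(II) Proof that the equations select the thickness of the film, and that it obeys the $2/3$ law.

We solve both for small speeds. Our starting point is the idea of Brownfield and Nguyen \cite{BN}. A static free surface, however large, is an exact traveling wave of speed zero. One can therefore take the speed as the only small parameter, invert the static operator at the large solution, and conclude with a fixed point argument. In \cite{BN} the static surface must stay away from the bottom. In our problem it is tangent to the wall, and the film comes from exactly this degeneracy.

\subsection{Traveling menisci for Navier--Stokes flow}
Let $d\in\{1,2\}$. We write points as $(x,y)\in\Rr\times\Rr^d$, and set $r=|y|$ and $e_r=y/r$. Gravity, of strength $\mathfrak g$, acts in the direction $e_x$. The container is a channel ($d=1$) of half-width $R$ or a tube ($d=2$) of radius $R$. The liquid has density $\varrho$, viscosity $\mu$ and surface tension $\varsigma$. A gas at constant pressure advances into it with velocity $Ue_x$. We measure lengths, velocities and stresses in units of $R$, $U$ and $\mu U/R$. The parameters are then the capillary, Bond and Laplace numbers
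\[
\gamma=\frac{\mu U}{\varsigma}>0,\qquad B=\frac{\varrho\mathfrak gR^2}{\varsigma}\ge0,\qquad L=\frac{\varrho\varsigma R}{\mu^2}\ge 0 .
\]
Only $\gamma$ depends on the speed. The Reynolds number is $L\gamma$.

In the frame of the meniscus, the free surface and the liquid are
\[
\Sigma=\{x=X(r),\ r<1-q\},\qquad \Omega=\{r<1\}\setminus\{x\le X(r),\ r<1-q\},
\]
where $X(0)=0$ and $X(r)\to-\infty$ as $r\to 1-q$. The unknown number $q\in(0,1)$ is the {\it thickness of the film}. The velocity $u$ and the pressure $p$, with its hydrostatic part removed, satisfy
\begin{equation}\label{NS}
\begin{cases}
L\gamma\, u\cdot\na u-\Delta u+\na p=0,\quad \di u=0&\text{in }\Omega,\\
u=-e_x&\text{on }\{r=1\},\\
u\cdot n=0,\quad (\Dd u\,n)_{\rm tan}=0&\text{on }\Sigma,
\end{cases}
\end{equation}
where $\Dd u=\na u+\na u^T$ and $n$ is the outer unit normal. The balance of normal stress is
\begin{equation}\label{normal}
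\cH+Bx+\gamma P=\text{const}\quad\text{on }\Sigma,\qquad P=p-n\cdot\Dd u\,n,\qquad \cH=-\di_y\frac{\na_yX}{\sqrt{1+|\na_yX|^2}}.
\end{equation}
Far behind the tip, the film is a parallel flow driven by the wall and by gravity:
\begin{equation}\label{far}
u-\cU_\infty(r)e_x\to0\ \text{ as }x\to-\infty,\qquad \Delta_y\cU_\infty=-B/\gamma,\quad \cU_\infty(1)=-1,\quad \cU_\infty'(1-q)=0 .
\end{equation}
A vector field is {\it symmetric} if it has the form $u^x(x,r)e_x+u^r(x,r)e_r$. A {\it traveling meniscus} is a classical solution of \eqref{NS}--\eqref{far} with $u$ symmetric and $u$, $\na u$ bounded. The case $d=2$, $B=0$ is Bretherton's problem. The case $d=1$, $B>0$ is the Landau--Levich problem for a bath of width $2R$ whose two walls are drawn upward.

We describe $\Sigma$ by the pair $(q,V)$, where
\[
r=(1-q)\rho,\qquad X'(r)=-g(V(\rho)),\qquad g(V)=\frac{V}{\sqrt{1-V^2}},\qquad 0\le\rho<1 .
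\]
Thus $V$ is the radial component of the normal pointing into the liquid, and $\cH=(1-q)^{-1}(V'+(d-1)V/\rho)$. Differentiating \eqref{normal} in $\rho$ gives the equivalent equation
\begin{equation}\label{eq:V}
\cD V=(1-q)^2Bg(V)-(1-q)\gamma\,\p_\rho P,\qquad \cD V:=V''+(d-1)(V/\rho)'.
\end{equation}

\subsection{Main results}
At zero speed there is no film, and \eqref{eq:V} is solved by the static meniscus $V_0$ that is tangent to the wall:
\begin{equation}\label{static}
\cD V_0=Bg(V_0),\qquad V_0(0)=0,\quad V_0(1)=1.
\end{equation}
Its meridional curvature at the wall is $\kappa=V_0'(1)$. When $B=0$ it is a half-circle or a hemisphere, and $\kappa=1$. Our first result gives traveling menisci near this large solution. It uses the notion of a $K$-admissible surface (Definition \ref{def:adm}). Roughly, this means that $q$ is comparable to $\gamma^{2/3}$, that the slope of the film is comparable to $(h-q)/\sqrt h$ where its thickness is $h$, and that higher derivatives obey the corresponding bounds. The constants of comparison are controlled by $K$.

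\begin{theo}\label{theo:exist}
Let $d\in\{1,2\}$, $B\ge0$ and $L\ge0$. There exist $\gamma_0>0$ and $K_0>0$ such that for every $\gamma\in(0,\gamma_0)$ there is a traveling meniscus with $K_0$-admissible surface and $|u|\le K_0$. Its surface is of class $C^{3,1/2}$ and its velocity is of class $C^{2,1/2}$. It converges exponentially to the flat film as $x\to-\infty$ and to a Poiseuille flow as $x\to+\infty$.

For every $K\ge K_0$ there is $\gamma_0(K)>0$ such that, if $\gamma<\gamma_0(K)$, this is the only traveling meniscus with $K$-admissible surface and $|u|\le K$.
\end{theo}

The formal theory describes the transition from film to meniscus by the Landau--Levich equation
\begin{equation}\label{LLode}
H'''=\frac{H-1}{H^3},\qquad H(-\infty)=1,\quad H(0)=2 .
\end{equation}
Let $H$ be its increasing solution, constructed in Lemma \ref{lemm:W}, and set
\[
\sa=\lim_{\xi\to+\infty}H''(\xi),\qquad \sfb=\lim_{\xi\to+\infty}\big(HH''-\tfrac12H'^2\big)(\xi).
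\]
The known numerical value of $\sa$ is $0.643\ldots$ \cite{Bre,Wil}. For $x<0$, let $h(x)$ denote the distance from $\Sigma$ to the wall, so that $X(1-h(x))=x$.

\begin{theo}\label{theo:law}
As $\gamma\to0$, the traveling meniscus of Theorem \ref{theo:exist} satisfies
\begin{equation}\label{law}
q=\frac{\sa}{\kappa}\,(3\gamma)^{2/3}\big(1+O(\gamma^{1/3})\big),\qquad \sup|V-V_0|=O(\gamma^{2/3}).
\end{equation}
If $x_*$ is defined by $h(x_*)=2q$, then $q^{-1}h\big(x_*+(3\gamma)^{-1/3}q\xi\big)\to H(\xi)$ locally uniformly in $\xi\in\Rr$. If $B=0$, the curvature at the tip is
\begin{equation}\label{tip}
\cH|_{r=0}=d\,\big(1+\sfb\,(3\gamma)^{2/3}+O(\gamma|\log\gamma|)\big).
\end{equation}
\end{theo}

Formula \eqref{tip} is Bretherton's law for the pressure jump across the advancing meniscus. For $d=1$, multiplying \eqref{static} by $V_0'$ and integrating gives $\kappa^2=2B+V_0'(0)^2$, and $0<V_0'(0)\le1$ by Lemma \ref{lemm:static}. Hence \eqref{law} contains both classical formulas for the dimensional thickness $Rq$.

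\begin{coro}
(i) (Bretherton's law.) If $B=0$, then $Rq/(R\gamma^{2/3})\to3^{2/3}\sa\approx1.34$ as $\gamma\to0$.

(ii) (The Landau--Levich law.) If $d=1$, $B>0$ and $\ell_c=\sqrt{\varsigma/(\varrho\mathfrak g)}$, then
\[
\lim_{\gamma\to0}\frac{Rq}{\ell_c\gamma^{2/3}}=\frac{3^{2/3}\sa}{\sqrt{2+\vartheta/B}}\quad\text{for some }\vartheta=\vartheta(B)\in(0,1].
\]
As the bath becomes wide, that is, as $B\to\infty$, this tends to $3^{2/3}\sa/\sqrt2\approx0.946$.
\end{coro}

\begin{rema}
We take the limit $\gamma\to0$ at fixed width, and do not treat a bath of infinite width directly. We also make no claim about non-admissible or non-symmetric solutions, or about stability.
\end{rema}

As in \cite{Puk,Sol}, we solve \eqref{NS} in a given domain and regard \eqref{normal} as an equation for the surface. Section \ref{sec:stress} shows that the normal stress is given by lubrication theory, up to an error which is uniformly controlled from the film to the tip. Such weighted energy estimates go back to the Saint-Venant estimates of \cite{LS}. The same section proves a contraction estimate for the error, which plays the role of the contraction estimate for the Dirichlet--Neumann operator in \cite{BN}.

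Using the thickness as the independent variable is a familiar device for thin-film equations; see for instance \cite{GGO}. Here it places the whole surface in a single chart. It also turns \eqref{LLode} into a contraction for Thompson's metric \cite{Tho}. Section \ref{sec:static} proves this and inverts the static operator. Existence is proved in Section \ref{sec:exist}. Theorem \ref{theo:law} and uniqueness are proved in Section \ref{sec:law}.

\begin{nota} The following conventions are used throughout.
\begin{itemize}
\item $\alpha=\frac12$, $\eps=(3\gamma)^{1/3}$, $t=1-\rho$, $\jt=t+\eps^2$ and $Z=1-V$.
\item Functions of $\rho$ are also regarded as functions of $t$. Primes on them denote $\p_\rho$.
\item Positive constants $c$, $C$ do not depend on $\eps$, and $a\asymp b$ means $ca\le b\le Ca$.
\item $\eps$ is always assumed small in terms of all the constants that have been fixed.
\end{itemize}
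\end{nota}

\section{The normal stress operator}\label{sec:stress}

\subsection{Known results}
We need Korn's inequality and the local Schauder estimates for the Stokes system.

\begin{prop}[\cite{KO}]\label{prop:Korn}
Let $\cO=\{(z',z_m):z'\in\cO',\ 0<z_m<a(z')\}\subset\Rr^m$. Assume that $\cO'$ is a ball, that its radius and the function $a$ lie between $1/A$ and $A$, and that $|\na a|\le A$. If $v\in H^1(\cO;\Rr^m)$ vanishes on the base or on the lateral boundary of $\cO$, then $\|v\|_{H^1}\le C(A,m)\|\Dd v\|_{L^2}$.
\end{prop}

\begin{prop}[\cite{ADN,SS}]\label{prop:Schauder}
Let $\cO_2$ be a ball of radius $2$, or the part of it on one side of a graph $\Gamma$ with $C^{3,\alpha}$ norm at most $A$. Let $\cO_1$ be the part of $\cO_2$ in the concentric unit ball. Suppose that $(v,\pi)\in H^1\times L^2$ is a weak solution of $-\Delta v+\na\pi=f$, $\di v=0$ in $\cO_2$. On $\Gamma$ assume either $v=0$ (and put $f_\Gamma=0$), or $v\cdot n=0$ and $(\Dd v\,n)_{\rm tan}=f_\Gamma$. Then
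\[
\|v\|_{C^{2,\alpha}(\cO_1)}+\|\na\pi\|_{C^\alpha(\cO_1)}\le C(A)\big(\|f\|_{C^\alpha(\cO_2)}+\|f_\Gamma\|_{C^{1,\alpha}(\Gamma)}+\|v\|_{H^1(\cO_2)}\big).
\]
\end{prop}

\subsection{Weighted Stokes estimates}
For $\rho\in[0,1)$, let $\ell=\frac14t\jt^{1/2}$ and $I_\rho=[0,1)\cap[\rho-\ell,\rho+\ell]$. Define
\[
\|f\|_\rho=\sup_{I_\rho}|f|+\ell^\alpha[f]_{C^\alpha(I_\rho)}.
\]
This norm is submultiplicative, and
\begin{equation}\label{lip}
\|f\|_\rho\le C\sup_{I_\rho}\big(|f|+t|f'|\big).
\end{equation}

\begin{defi}\label{def:adm}
The pair $(q,V)$ is $K$-admissible if $K^{-1}\eps^2\le q\le K\eps^2$, $V\in C^2[0,1)$, $V(0)=V''(0)=0$, and for all $\rho\in[0,1)$
\[
V\ge\frac\rho K,\qquad \frac{t^2}{K\jt}\le1-V\le\frac{Kt^2}{\jt},\qquad |V'|\le\frac{Kt}{\jt},\qquad \|V''\|_\rho\le\frac K{\jt}.
\]
The distance between two such pairs is $\fd=\eps^{-2}|q_1-q_2|+|||V_1-V_2|||$, where
\[
|||Y|||=\sup_\rho\ \jt\big(t^{-2}|Y|+t^{-1}|Y'|+\|Y''\|_\rho\big).
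\]
\end{defi}

The $K$-admissible pairs form a convex set, and they satisfy $V(1)=1$ and $V'(1)=0$. In the rest of this section $(q,V)$ is $K$-admissible, and constants depend on $(d,B,L,K)$.

The odd extension of $V$ is $C^{2,\alpha}$ near $0$, so $\Sigma$ is $C^{3,\alpha}$ at the tip. Each $x<0$ corresponds to one value of $\rho$, and $h(x)=q+(1-q)t\asymp\jt$. We put $h=1$ for $x\ge0$. Direct computation gives
\begin{equation}\label{hder}
h'=\frac1{g(V)},\qquad h''=\frac{V'}{(1-q)V^3},\qquad h'''=\frac{h'}{(1-q)^2}\Big(\frac{3V'^2}{V^4}-\frac{V''}{V^3}\Big),
\end{equation}
where primes on $h$ denote $\p_x$. Introduce the weight
\[
\fm(x)=\frac{h-q}{\sqrt h}\quad(x\le0),\qquad \fm(x)=(1-q)e^{-\delta x/2}\quad(x\ge0),
\]
where $\delta\in(0,1)$ will be fixed in Lemma \ref{lemm:Stokes}.

For a field on $\Omega$ or on $\Sigma$, we write $f=O_m(a)$ when the following holds at every point of $\overline\Omega$, with abscissa $x$. The restriction of $f$ to the ball of radius $c\,h(x)$ about this point, dilated by $1/h(x)$, has $C^{m,\alpha}$ norm at most $Ca(x)$.

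By \eqref{hder} and admissibility, in the region $\rho\ge1/8$ we have
\begin{equation}\label{geom}
h'\asymp\fm,\qquad h'=O_2(\fm),\qquad |h'|+|h\,\p_x\log\fm|\le C\sqrt h .
\end{equation}
In that region an $x$-interval of length $ch$ corresponds to a $\rho$-interval of length comparable to $h\fm\asymp\ell$. Hence for functions on $\Sigma$, the bounds $f=O_0(a)$ and $\|f\|_\rho\le Ca$ are equivalent for all the weights $a$ used below.

\begin{lemm}\label{lemm:Stokes}
Let $f=O_0(\fm h^{-2})$ and $f_\Sigma=O_1(\fm h^{-1})$ be symmetric, with $f_\Sigma$ tangent to $\Sigma$. Then the problem
\[
-\Delta v+\na\pi=f,\quad\di v=0\ \text{ in }\Omega,\qquad v|_{r=1}=0,\qquad v\cdot n=0,\quad(\Dd v\,n)_{\rm tan}=f_\Sigma\ \text{ on }\Sigma
\]
has a unique symmetric solution $v\in H^1(\Omega)$. It satisfies $v=O_2(\fm)$ and $\na\pi=O_0(\fm h^{-2})$. The solution map is bounded in the corresponding norms, uniformly in $\eps$.
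\end{lemm}

\begin{proof}
{\it Step 1.} Existence. Let $x_0$ be the abscissa where $\rho=1/2$, so that $-x_0\asymp1$. Choose an increasing $C^{1,1}$ function $s(x)$ with
\[
s(x_0)=0,\qquad s'=1/h\ \text{ for }x\le x_0,\qquad s=x\ \text{ for }x\ge1,
\]
and with $s'\asymp1$, $|s''|\le C$ on $[x_0,1]$. Let $\Omega_k=\Omega\cap\{k<s<k+1\}$ and $\Sigma_k=\Sigma\cap\overline{\Omega_k}$ for $k\in\mathbb Z$. By \eqref{geom}, $h$ and $\fm$ vary by a bounded factor on each cell. We denote one of their values there by $h_k$ and $\fm_k$. Then $|\Omega_k|\asymp h_k^2$ and $|\Sigma_k|\le Ch_k$.

For symmetric fields $v$ vanishing on the wall,
\begin{equation}\label{Korn}
\|v/h\|_{L^2(\Omega_k)}+\|v/\sqrt h\|_{L^2(\Sigma_k)}+\|\na v\|_{L^2(\Omega_k)}\le C\|\Dd v\|_{L^2(\Omega_k)}.
\end{equation}
For $k\ge0$ this is Proposition \ref{prop:Korn} together with the trace inequality. For $k<0$, apply the same results to the dilated section of $\Omega_k$ in the $(x,r)$-plane. There $r\asymp1$, and the only further entry of $\na v$, namely $v^r/r$ when $d=2$, is diagonal.

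The data satisfy
\begin{equation}\label{data}
a_k:=\|hf\|_{L^2(\Omega_k)}+\|\sqrt hf_\Sigma\|_{L^2(\Sigma_k)}\le C\fm_k .
\end{equation}
Since $\fm$ decays exponentially at both ends, $\sum a_k^2<\infty$. The Lax--Milgram theorem gives a unique weak solution among symmetric, divergence-free $H^1$ fields that vanish on the wall and are tangent to $\Sigma$. By averaging over $O(d)$, the weak formulation also holds for non-symmetric test fields, and this provides $\pi$. The flux of $v$ through the sections $\{x=\text{const}\}$ is constant, hence zero.

{\it Step 2.} Localization. Set
\[
\Theta=-\Big(r^{1-d}\int_r^1v^x(x,\sigma)\sigma^{d-1}d\sigma\Big)e_r .
\]
Then $\di_y\Theta=v^x$ and $\p_x\Theta=-v^re_r$. Because the flux is zero, $\Theta$ vanishes on the boundary of each section. It is also curl-free in $y$. Therefore, in $L^2$ of each section,
\[
\|\na\Theta\|=\|v\|,\qquad \|\Theta\|\le Ch\|v\|.
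\]
Fix $k$ and let $\omega=1/\cosh(\delta(s-k))$. The field $\varphi=\omega^2v-(\omega^2)'\Theta$ is divergence-free, vanishes on the wall and is tangent to $\Sigma$. We have $h|(\omega^2)'|+h^2|(\omega^2)''|\le C\delta\omega^2$. With $\omega_l=1/\cosh(\delta(l-k))$, it follows from \eqref{Korn} that
\[
\|\na\varphi-\omega^2\na v\|_{L^2(\Omega_l)}\le C\delta\omega_l^2\|\na v\|_{L^2(\Omega_l)}.
\]
We test the equation with $\varphi$, use \eqref{Korn}, and fix $\delta$ small. This gives
\begin{equation}\label{SV}
\sum_l\omega_l^2\|\na v\|_{L^2(\Omega_l)}^2\le C\sum_l\omega_l^2a_l^2 .
\end{equation}
Since $\omega$ decays exponentially, \eqref{SV} also holds for any symmetric solution with zero flux and bounded gradient.

By \eqref{geom}, $|\p_s\log\fm|\le\delta/2$ outside an $s$-interval of bounded length, on which $\fm\asymp1$. Hence $\fm_l\le C\fm_ke^{\delta|k-l|/2}$. Now \eqref{data} and \eqref{SV} yield $\|\na v\|_{L^2(\Omega_k)}\le C\fm_k$.

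{\it Step 3.} Pointwise bounds. By symmetry, a ball of radius $ch$ carries at most a fraction $Ch^{d-1}$ of the $L^2$ mass of $v$, or of $\na v$, on the cells that it meets. After dilation by $1/h$, the $H^1$ norm of $v$ on this ball is thus at most $C\fm$. The dilated boundary is uniformly $C^{3,\alpha}$. Proposition \ref{prop:Schauder} completes the proof.
\end{proof}

\subsection{Lubrication estimates}
For $0<h\le1$, let $N(r;h)$ solve $\Delta_yN=1$ in $1-h<r<1$, with $N=0$ at $r=1$ and $\p_rN=0$ at $r=1-h$. Set
\[
A(h)=\int_{1-h}^1r^{d-1}dr,\qquad J(h)=-\int_{1-h}^1Nr^{d-1}dr,
\]
\[
Q=A(q)-\frac B\gamma J(q),\qquad G(h)=\frac{Q-A(h)}{J(h)},\qquad \cU(r;h)=-1+G(h)N(r;h).
\]
Then $\cU(r;h)e_x$ is the exact parallel flow in a layer of thickness $h$ with flux $-\int\cU r^{d-1}dr=Q$. Its pressure gradient is $G(h)e_x$. Note that $\cU(\cdot;q)=\cU_\infty$, and that $\cU(\cdot;1)e_x$ is a Poiseuille flow.

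Put $z=(1-r)/h$. For $h\le15/16$, the quotients $N/h^2$, $A/h$ and $J/h^3$ are smooth functions of $(z,h)$ up to $h=0$. At $h=0$ they equal $z^2/2-z$, $1$ and $1/3$. In particular $Q=q(1+O(\eps))$. Moreover, the stream function
\[
\Psi(r;h)=-\int_r^1\cU(\sigma;h)\sigma^{d-1}d\sigma
\]
is $h$ times a smooth function of $(z,h,Q/h)$.

We now define an approximate flow. Let $\chi_1$ be a fixed smooth function of $\rho=\rho(x)$, equal to $1$ for $\rho\ge1/2$ and to $0$ for $\rho\le1/4$, extended by $0$ to $x\ge0$. Let $\chi_3(x)$ be smooth, equal to $0$ for $x\le1$ and to $1$ for $x\ge2$. Let $\chi_2=1-\chi_1-\chi_3$. Choose a smooth function $\psi_2(r)$, depending affinely on $Q$, with $\psi_2(1)=0$, $\psi_2'(1)=-1$, and $\psi_2=Q$ for $r\le3/4$. Define
\[
\psi=\chi_1\Psi(r;h(x))+\chi_2\psi_2(r)+\chi_3\Psi(r;1),\qquad u_a=r^{1-d}(\p_r\psi\,e_x-\p_x\psi\,e_r),
\]
and let $p_a(x)$ satisfy $p_a'=\chi_1G(h)+\chi_3G(1)$. The field $u_a$ is divergence-free and equals $-e_x$ on the wall. It is tangent to $\Sigma$, because $\psi=Q$ there. Let
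\[
f_a=L\gamma\,u_a\cdot\na u_a-\Delta u_a+\na p_a .
\]

For $x\le x_0$, the components of $h^2f_a$ and of $h\,\Dd u_a|_\Sigma$ are smooth functions of the two groups of variables
\begin{equation}\label{groups}
(z,\,h,\,Q/h)\qquad\text{and}\qquad(h',\,hh'',\,h^2h''').
\end{equation}
The second of these tensors does not involve $h'''$. {\it Both vanish when the second group vanishes}, because parallel flows are exact solutions and are free of stress at $r=1-h$. For $x_0\le x\le2$ we have $\fm\asymp h\asymp1$, and for $x\ge2$ we have $f_a=0$. So \eqref{geom} gives
\begin{equation}\label{resid}
u_a=O_2(1),\qquad f_a=O_0(\fm h^{-2}),\qquad \Dd u_a|_\Sigma=O_1(\fm h^{-1}).
\end{equation}

\begin{prop}\label{prop:flow}
Problem \eqref{NS} has a symmetric solution $u=u_a+v$, $p=p_a+\pi$ with
\[
v=O_2(\fm),\qquad \na\pi=O_0(\fm h^{-2}).
\]
For any fixed $K'$ and small $\eps$, every symmetric solution with flux $Q$, bounded gradient and velocity at most $K'$ has the same velocity $u$.
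\end{prop}

\begin{proof}
The correction $v$ must solve the problem in Lemma \ref{lemm:Stokes} with
\begin{equation}\label{veq}
f=-f_a-L\gamma\big(u_a\cdot\na v+v\cdot\na u_a+v\cdot\na v\big),\qquad f_\Sigma=-(\Dd u_a\,n)_{\rm tan}.
\end{equation}
If $v=O_2(\fm)$, the bracket is $O_0(\fm h^{-1})$. By \eqref{resid} and Lemma \ref{lemm:Stokes}, the resulting map is, for small $\gamma$, a contraction of a ball of fixed radius in the norm of $O_2(\fm)$.

Let $\wt u$ be another solution as in the statement. Then $\wt v=\wt u-u$ has zero flux. It solves the Stokes problem with $f=-L\gamma(\wt u\cdot\na\wt v+\wt v\cdot\na u)$ and $f_\Sigma=0$. By \eqref{Korn}, $a_l\le C\gamma\|\na\wt v\|_{L^2(\Omega_l)}$, where $C$ also depends on $K'$. Hence \eqref{SV} forces $\wt v=0$.
\end{proof}

Let $\cN(q,V)$ denote the right-hand side of \eqref{eq:V}, computed with this flow. We separate from it a regularized gravity term and a lubrication term. Define
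\[
g_\eps(V)=\frac V{\sqrt{1+\eps^2-V^2}}\quad(|V|\le1),\qquad g_\eps(V)=\pm\frac1\eps\quad(\pm V\ge1),
\]
and write
\begin{equation}\label{split}
\cN(q,V)=Bg_\eps(V)-F(q,V)+\cE(q,V),\qquad F(q,V)=\frac{\eps^3\rho\,t}{(t+q)^3\sqrt{2Z}} .
\end{equation}

\begin{theo}\label{theo:lub}
The error $\cE(q,V)$ vanishes at $\rho=0$, and
\begin{equation}\label{Ebound}
\|\cE(q,V)\|_\rho\le C\big(\eps^3\jt^{-2}+B\eps^2\jt^{-3/2}\big)\le C\eps^2\jt^{-3/2}.
\end{equation}
For two $K$-admissible pairs at distance $\fd$,
\begin{equation}\label{Econtr}
\|\cE(q_1,V_1)-\cE(q_2,V_2)\|_\rho\le C\fd\,\eps^2\jt^{-3/2}.
\end{equation}
\end{theo}

\begin{proof}
{\it Step 1.} The bound \eqref{Ebound}. By symmetry $\p_\rho P=0$ at the tip, so $\cE$ vanishes there. For $\rho\le3/4$ the bound is immediate: $\|\p_\rho P\|_\rho\le C$, $\|F\|_\rho\le C\eps^3$, and $\|(1-q)^2g(V)-g_\eps(V)\|_\rho\le C\eps^2$.

For $\rho\ge1/2$ we have $\p_\rho P=-(1-q)g(V)\p_xP$, the derivative being taken along $\Sigma$. Hence
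\begin{equation}\label{Nfilm}
\cN=(1-q)^2g(V)\Big\{B\Big(1-\frac{J(q)}{J(h)}\Big)-\gamma\frac{A(h)-A(q)}{J(h)}+\gamma\,\p_x(P-p_a)\Big\}.
\end{equation}
Proposition \ref{prop:flow} and \eqref{resid} give $\p_x(P-p_a)=O_0(\fm h^{-2})$. Also $g(V)=1/h'=O_0(1/\fm)$. So the last term of \eqref{Nfilm} contributes $O_0(\eps^3h^{-2})$.

The other two terms are explicit functions of $(t,q,V)$. First,
\[
\gamma\frac{A(h)-A(q)}{J(h)}=\frac{\eps^3t}{(t+q)^3}\big(1+O(\jt)\big),\qquad g(V)=\frac{1+O(Z)}{\sqrt{2Z}},\qquad F\le C\eps^3\jt^{-5/2}.
\]
So the middle term contributes $-F+O(\eps^3\jt^{-3/2})$. Second, we claim that
\[
(1-q)^2g(V)\Big(1-\frac{J(q)}{J(h)}\Big)-g_\eps(V)=O(\eps^2\jt^{-3/2}).
\]
For $t\le\eps^2$, both terms are $O(1/\eps)$, because $g(V)\le C\eps/t$ and $1-J(q)/J(h)$ is $t/h$ times a smooth function of $(q/h,h)$. For $t\ge\eps^2$, use $g(V)\le Ct^{-1/2}$, $J(q)/J(h)\le C\eps^6t^{-3}$ and $|g(V)-g_\eps(V)|\le C\eps^2t^{-3/2}$.

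The bounds on these two explicit errors persist after applying one or two of the operators $t\p_t$, $q\p_q$, $Z\p_V$. Since $t|V'|\le CZ$, \eqref{lip} yields \eqref{Ebound}. It also shows that the explicit errors satisfy \eqref{Econtr}.

{\it Step 2.} A map between the two domains. It remains to prove \eqref{Econtr} for the term containing the flow. By convexity we may subdivide the segment joining the two pairs, and assume that $\fd$ is small. Regard $X_i$ and $h_i$ as functions of $\rho$. Where $\rho\ge1/8$, consider the map given in the $(x,r)$-plane by
\[
\big(X_1(\rho),\,1-zh_1(\rho)\big)\mapsto\big(X_2(\rho),\,1-zh_2(\rho)\big),\qquad 0\le z\le1 .
\]
The diagonal entries of its derivative are $(1-q_2)g(V_2)/((1-q_1)g(V_1))$ and $h_2/h_1$. Both are $1+O_2(\fd)$, and the off-diagonal entry is $O_2(\fd)$.

Near the tip, consider instead the displacement $\big(X_2-X_1,\ \frac{q_1-q_2}{1-q_1}y\big)$, with $X_2-X_1$ evaluated at $\rho=r/(1-q_1)$. Multiply it by a cutoff equal to $1$ for $r\le1/4$, $x\le0$ and to $0$ for $r\ge1/2$ or $x\ge1$. The two displacements agree on the free surface where $1/8\le\rho\le1/4$, and we glue them there by a partition of unity in $x$.

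The result is a symmetric diffeomorphism $\Xi$ from the first fluid domain onto the second. It preserves the wall and the parameter $\rho$ on the free surface, is the identity for $x\ge1$, and satisfies $\na\Xi=I+O_2(\fd)$.

{\it Step 3.} Comparison of the flows. Where $\rho\ge1/4$, $\Xi$ preserves $z$ and $\chi_1$. It changes the first group in \eqref{groups} by $O(\fd)$. By \eqref{hder} it changes the second group by $O(\fd\fm)$. These bounds hold in the local H\"older norms used in \eqref{resid}. In the rest of the domain, $u_a$ and $\na p_a$ are smooth and depend on the pair only through $Q$. Therefore
\begin{gather*}
u_{a,2}\circ\Xi-u_{a,1}=O_2(\fd),\qquad f_{a,2}\circ\Xi-f_{a,1}=O_0(\fd\fm h^{-2}),\\
(\Dd u_{a,2})\circ\Xi-\Dd u_{a,1}=O_1(\fd\fm h^{-1})\quad\text{on the free surface}.
\end{gather*}
Pull back the second correction by the Piola transform:
\[
\hat v=\det(\na\Xi)(\na\Xi)^{-1}v_2\circ\Xi,\qquad \hat\pi=\pi_2\circ\Xi .
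\]
Then $\hat v$ is divergence-free, vanishes on the wall and is tangent to the first surface. Moreover $\hat v-v_2\circ\Xi=O_2(\fd\fm)$. Hence $(\hat v,\hat\pi)$ solves the problem \eqref{veq} of the first domain, up to errors $O_0(\fd\fm h^{-2})$ in $f$ and $O_1(\fd\fm h^{-1})$ in $f_\Sigma$. Apply Lemma \ref{lemm:Stokes} to the difference, and absorb the terms carrying the factor $L\gamma$. We obtain
\[
\hat v-v_1=O_2(\fd\fm),\qquad \na(\hat\pi-\pi_1)=O_0(\fd\fm h^{-2}).
\]
So the last term of \eqref{Nfilm} changes by $O_0(\fd\eps^3h^{-2})$. For $\rho\le3/4$, the term $\gamma\p_\rho P$ changes by $O_0(\fd\eps^3)$. This proves \eqref{Econtr}.
\end{proof}

\section{The static meniscus and the transition layer}\label{sec:static}

\subsection{The two limiting problems}
Since $\cD Y=\rho^{-d}(\rho^{d+1}(Y/\rho)')'$, functions $Y\in C^1[0,1]$ with $Y(0)=0$ and $\cD Y\in L^1$ satisfy
\begin{equation}\label{first}
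(Y/\rho)'=\rho^{-d-1}\int_0^\rho\sigma^d\,\cD Y\,d\sigma,\qquad Y'(1)-Y(1)=\int_0^1\rho^d\,\cD Y\,d\rho .
\end{equation}
The solution of $-\cD Y=f$, $Y(0)=Y(1)=0$ is
\begin{equation}\label{Green}
\cG f(\rho)=\frac\rho d\int_0^1\big(\max(\rho,\sigma)^{-d}-1\big)\sigma^df(\sigma)\,d\sigma .
\end{equation}

\begin{lemm}\label{lemm:D}
Let $Y\in C^1[0,1]\cap C^2(0,1)$ with $Y(0)=0$, and let $f\in L^1(0,1)$ be continuous on $[0,1)$.

(i) If $Y(1)=0$ and $\cD Y-aY=f$ with $a\ge0$, then
\[
|Y|\le\cG|f|\le\rho\int_0^1\min(t,t')\,|f|\,dt',
\]
where $f$ is evaluated at $1-t'$.

(ii) If $\cD Y=f$, $|f|\le\jt^{-1}$ and $\|f\|_{L^1}\le1$, then $|(Y/\rho)'|\le C$. If also $f(0)=0$ and $\|f\|_\rho\le\jt^{-1}$, then $Y''(0)=0$ and $\|Y''\|_\rho\le C\jt^{-1}$.
\end{lemm}

\begin{proof}
The zeroth-order coefficient of $\cD$ is $-(d-1)/\rho^2\le0$. So (i) follows from the maximum principle and \eqref{Green}.

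For (ii), the first bound follows from \eqref{first}. For the second, write $Y''=f-(d-1)(Y/\rho)'$. Near the axis use $(Y/\rho)'=\int_0^1\sigma^df(\rho\sigma)d\sigma$. For $\rho\ge1/4$ use $|(Y/\rho)''|\le C(|f|+|(Y/\rho)'|)$ and \eqref{lip}.
\end{proof}

\begin{lemm}\label{lemm:static}
Problem \eqref{static} has a unique solution. It belongs to $C^1[0,1]$ and satisfies $e^{-2B}\rho\le V_0\le\rho$ and $\kappa\ge1$. In particular $t\le1-V_0\le Ct$.
\end{lemm}

\begin{proof}
Since $g(\rho)\le t^{-1/2}$ is integrable, Schauder's theorem gives a fixed point $V_0\in C[0,1]$ of
\[
V\mapsto\rho-B\,\cG\big[g(\min(V^+,\rho))\big].
\]
Clearly $V_0\le\rho$, and $V_0\ge0$ by the maximum principle. So $V_0$ solves \eqref{static}. By \eqref{first}, $v=V_0/\rho$ is nondecreasing, and $v'\le Bv\int_0^1t^{-1/2}dt=2Bv$. As $v(1)=1$, the stated bounds follow. Uniqueness follows from the maximum principle, since $g$ is increasing.
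\end{proof}

For the transition layer we use the operator\[
\cT W(\tau)=\int_0^\tau(\tau-\sigma)\frac{\sigma}{(1+\sigma)^3\sqrt{2W(\sigma)}}\,d\sigma .
\]
It preserves the class of continuous functions with $W\asymp\tau^2/(1+\tau)$. It reverses order and is homogeneous of degree $-1/2$. Consequently, for every $\tau>0$,
\begin{equation}\label{Thompson}
\sup_{(0,\tau]}|\log\cT W_1-\log\cT W_2|\le\frac12\sup_{(0,\tau]}|\log W_1-\log W_2| .
\end{equation}

\begin{lemm}\label{lemm:W}
The operator $\cT$ has a unique fixed point $W_*\asymp\tau^2/(1+\tau)$ on $(0,\infty)$, and $W_*''\asymp(1+\tau)^{-5/2}$. The solution of $H'=\sqrt{2W_*(H-1)}$, $H(0)=2$ is global and solves \eqref{LLode}. Moreover
\[
\sa=\int_0^\infty W_*''\,d\tau,\qquad \sfb=\int_0^\infty(1+\tau)W_*''\,d\tau .
\]
\end{lemm}

\begin{proof}
By \eqref{Thompson}, $\cT$ is a contraction for the complete metric $\sup|\log W_1-\log W_2|$. The bounds on $W_*$ show that $H$ is global and tends to $1$ at $-\infty$ and to $\infty$ at $+\infty$. With $\tau=H-1$ we have $H''=W_*'$, and so $H'''=W_*''H'=(H-1)/H^3$. Finally, $HH''-\frac12H'^2=(1+\tau)W_*'-W_*$, and the derivative of this expression is $(1+\tau)W_*''$.
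\end{proof}

\subsection{Inversion of the static operator}
Admissible profiles satisfy three boundary conditions, while $\cD$ has order two. We use the size of the lubrication term as a free parameter to meet the third condition.

Given $\Lambda,\Lambda_1,M\ge1$, let $\cK$ be the set of triples $(q,w,E)$, where $w$ and $E$ are continuous functions of $\rho\in[0,1)$, $w$ is locally Lipschitz, and
\begin{equation}\label{setK}
\begin{gathered}
\Lambda^{-1}\eps^2\le q\le\Lambda\eps^2,\qquad \Lambda^{-1}\le w\le\Lambda,\qquad \sup w\le\Lambda\inf w,\qquad |tw'|\le\Lambda_1,\\
E|_{\rho=0}=0,\qquad \|E\|_\rho\le M\eps^2\jt^{-3/2}.
\end{gathered}
\end{equation}
This set is convex, and compact for locally uniform convergence. To each triple we associate
\[
\Phi=q^{3/2}\rho\,(t+q)^{-5/2}w^{-1/2}.
\]
The reason for this choice is the identity
\begin{equation}\label{ident}
F(q,V)=\lambda\Phi\qquad\text{if}\quad w=\frac{(t+q)Z}{t^2}\ \text{ and }\ \lambda=\frac{\eps^3}{\sqrt2\,q^{3/2}} .
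\end{equation}
In this subsection and in Section \ref{sec:exist}, the constants $c$, $C$ depend only on $(d,B)$. Constants $C_\Lambda$ may also depend on $\Lambda$, and $C_M$, $O_M$ on $\Lambda$ and $M$. We assume $M\eps\le1$.

\begin{prop}\label{prop:invert}
For $(q,w,E)\in\cK$ there is a unique pair $(\lambda,V)\in(0,\infty)\times C^1[0,1]$ such that
\begin{equation}\label{BVP}
\cD V=Bg_\eps(V)-\lambda\Phi+E,\qquad V(0)=0,\quad V(1)=1,\quad V'(1)=0 .
\end{equation}
It satisfies
\begin{equation}\label{invest}
\lambda\int_0^1\rho^d\Phi\,d\rho=\kappa+O_M(\eps),\qquad |V-V_0|\le C_M\eps^2\rho,\qquad |g_\eps(V)|\le C_\Lambda\jt^{-1/2}.
\end{equation}
\end{prop}

\begin{proof}
First drop the condition $V'(1)=0$. The function $g_\eps$ is bounded, Lipschitz and nondecreasing. By Schauder's theorem and Lemma \ref{lemm:D}(i), for every $\lambda\ge0$ there is a unique solution $V_\lambda$. The number $V_\lambda'(1)$ is continuous in $\lambda$ by Lemma \ref{lemm:D}(i) and \eqref{first}. It is strictly decreasing in $\lambda$ by Hopf's lemma.

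Now suppose that $\lambda\int\rho^d\Phi\le2\kappa$. Then $\lambda\le C_\Lambda$ and $\int t\lambda\Phi\,dt\le C_\Lambda\eps^2$. Put $e(t)=\min(t^{-1/2},\eps^2t^{-3/2})$, so that
\[
\int_0^1e\,dt\le C\eps,\qquad \int_0^1te\,dt\le C\eps^2,\qquad |E|\le Me,\qquad |g(V_0)-g_\eps(V_0)|\le Ce .
\]
Lemma \ref{lemm:D}(i), applied to $V_\lambda-V_0$, gives
\[
|V_\lambda-V_0|\le\rho\big(C_\Lambda\eps^2+CM\min(\eps t,\eps^2)\big).
\]
In particular $V_\lambda\ge0$. Also, for small $\eps$, we have $1-V_\lambda\ge t/4$ whenever $t\ge4C_\Lambda\eps^2$. On this range we use $g_\eps'(V)\le2(1-V)^{-3/2}$, and on its complement we use $|g_\eps|\le1/\eps$. We find
\[
|g_\eps(V_\lambda)|\le C_\Lambda\jt^{-1/2},\qquad |g_\eps(V_\lambda)-g(V_0)|\le C_Me .
\]
The second identity in \eqref{first} now gives
\[
V_\lambda'(1)=\kappa-\lambda\int_0^1\rho^d\Phi\,d\rho+O_M(\eps).
\]
So $V'_\lambda(1)$ changes sign on the range of $\lambda$ considered. Its unique zero satisfies \eqref{invest}.
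\end{proof}

\section{Existence of slowly traveling menisci}\label{sec:exist}

\begin{proof}[Proof of existence in Theorem \ref{theo:exist}]
Given $(q,w,E)\in\cK$, let $(\lambda,V)$ be the solution of \eqref{BVP}, and define
\[
\wt q=\eps^2(\sqrt2\lambda)^{-2/3},\qquad \wt w=\frac{(t+q)Z}{t^2},\qquad \wt E=\cE(q,V).
\]
We choose $\Lambda$, $\Lambda_1$, $M$ and $\eps$, in this order, so that this defines a continuous map from $\cK$ to itself.

{\it Step 1.} Choice of $\Lambda$. By \eqref{BVP} and \eqref{invest},
\[
|\cD V|\le C_\Lambda\big(\jt^{-1/2}+\eps\jt^{-3/2}\big).
\]
Lemma \ref{lemm:D}(ii) gives $|(V/\rho)'|\le C_\Lambda$. Hence
\begin{equation}\label{Ztt}
\p_t^2Z=\lambda\Phi-E+O\big(C_\Lambda\jt^{-1/2}\big),\qquad Z=\p_tZ=0\ \text{ at }t=0 .
\end{equation}
Let $m_-$ and $m_+$ be the infimum and supremum of $\lambda w^{-1/2}$. By \eqref{setK}, $m_+\le\Lambda^{1/2}m_-$. Since
\[
\int_0^1\rho^{d+1}q^{3/2}(t+q)^{-5/2}dt\to\frac23\quad\text{as }q\to0,
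\]
\eqref{invest} implies $m_-\le2\kappa$ and $m_+\ge\kappa$. It follows that $m_-$, $m_+$ and $\lambda$ all lie between $\kappa\Lambda^{-1/2}$ and $2\kappa\Lambda^{1/2}$.

For $t\le1/2$ we have, with absolute constants,
\[
\int_0^t(t-t')(1-t')\,q^{3/2}(t'+q)^{-5/2}dt'\asymp\frac{t^2}{t+q}.
\]
Integrating \eqref{Ztt} twice, and using $|E|\le M\jt^{-1/2}$, we get
\[
cm_--C_M\jt^{1/2}\le\wt w\le Cm_++C_M\jt^{1/2}.
\]
There is $t_M>0$, independent of $\eps$, such that the error terms can be absorbed for $t\le t_M$. For $t\ge t_M$, \eqref{invest} and Lemma \ref{lemm:static} give $1/2\le\wt w\le C$. In both ranges, $cm_-\le\wt w\le Cm_+$. Therefore
\[
c\Lambda^{-1/2}\le\wt w\le C\Lambda^{1/2},\qquad \sup\wt w\le C\Lambda^{1/2}\inf\wt w,\qquad c\Lambda^{-1/3}\le\eps^{-2}\wt q\le C\Lambda^{1/3}.
\]
Here $c$ and $C$ depend only on $(d,B)$. We fix $\Lambda$ so large that $\wt q$ and $\wt w$ satisfy the first three conditions in \eqref{setK}.

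{\it Step 2.} Choice of $\Lambda_1$ and $M$. Integrating \eqref{Ztt} once, and using $|E|\le\eps\jt^{-3/2}$, gives $|V'|\le C_\Lambda t/\jt$. Hence $|t\wt w'|\le C_\Lambda$, and we take $\Lambda_1$ to be this constant.

Step 1 gives $Z\asymp t^2/\jt$, and so $Z+\eps^2\asymp\jt$. By \eqref{lip},
\[
\|\lambda\Phi\|_\rho+\|g_\eps(V)\|_\rho+\|E\|_\rho\le C(\Lambda,\Lambda_1)\jt^{-1}.
\]
All three functions vanish at $\rho=0$, so Lemma \ref{lemm:D}(ii) bounds $\|V''\|_\rho$. In addition, $V\ge\frac12e^{-2B}\rho$ by \eqref{invest}. Thus $(q,V)$ is $K$-admissible for a constant $K$ {\it independent of $M$}. In particular $\wt E$ is well defined. We take $M$ to be the constant in \eqref{Ebound} for this $K$. For small $\eps$, we then have $(\wt q,\wt w,\wt E)\in\cK$.

{\it Step 3.} Continuity and conclusion. Fix $\eps$, and let a sequence converge in $\cK$. The corresponding pairs $(\lambda_n,V_n)$ are bounded in $\Rr\times C^{1,1}[0,1]$, and $V_n$ is locally bounded in $C^{2,\alpha}[0,1)$. Every limit point solves the limiting problem \eqref{BVP}. By uniqueness, the whole sequence converges to its solution. Hence $\wt q_n$ and $\wt w_n$ converge to the right limits, and the surfaces converge locally in $C^3$.

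The flows $(u_n,\na p_n)$ are uniformly bounded in $C^{2,\alpha}\times C^\alpha$. Every local limit point solves \eqref{NS} in the limiting domain and has the limiting flux. By Proposition \ref{prop:flow} it is the flow associated with that domain. So $\wt E_n$ also converges to the right limit.

The Schauder--Tychonoff theorem now provides a fixed point. At this point \eqref{ident} holds and $E=\cE(q,V)$. By \eqref{split}, equation \eqref{BVP} is then \eqref{eq:V}. Thus the flow of Proposition \ref{prop:flow} satisfies \eqref{normal} as well as \eqref{NS}. Finally, $h-q$ and $\fm$ decay exponentially by \eqref{geom}. This gives \eqref{far} and the stated behavior at both ends.
\end{proof}

\section{Film thickness and uniqueness}\label{sec:law}

Let $(q,V)$ be any $K$-admissible solution of
\begin{equation}\label{reduced}
\cD V=Bg_\eps(V)-F(q,V)+\cE(q,V).
\end{equation}
Constants may again depend on $(d,B,L,K)$. We have
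\begin{equation}\label{S}
\p_t^2Z=\frac{\eps^3t}{(t+q)^3\sqrt{2Z}}+S,\qquad S=-\frac t\rho F-Bg_\eps(V)-\cE+(d-1)(V/\rho)'.
\end{equation}
Admissibility and \eqref{Ebound} give $|S|\le C\jt^{-1/2}$. Introduce the inner variables
\[
\tau=t/q\in(0,1/q],\qquad W(\tau)=\eps^{-2}Z(q\tau)\asymp\frac{\tau^2}{1+\tau}.
\]
Integrating \eqref{S} twice, we obtain
\begin{equation}\label{inner}
W=\cT W+\mathcal R,\qquad \mathcal R(\tau)=\eps^{-2}\int_0^{q\tau}(q\tau-t)S\,dt,\qquad \frac{|\mathcal R|}{\cT W}\le C\eps\sqrt{1+\tau}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{theo:law}]
The bound on $V-V_0$ is part of \eqref{invest}. Since $W$ and $\cT W$ are comparable, \eqref{inner} gives $|\log W-\log\cT W|\le C\eps\sqrt{1+\tau}$. Combining this with \eqref{Thompson} and $W_*=\cT W_*$, we get
\begin{equation}\label{WWstar}
|\log W(\tau)-\log W_*(\tau)|\le 2C\eps\sqrt{1+\tau}.
\end{equation}
Note also that $1-\rho=t\le C\eps\sqrt{1+\tau}$. Therefore
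\begin{equation}\label{Finner}
F=\frac{\eps^2}{q^2}\,W_*''(\tau)\big(1+O(\eps\sqrt{1+\tau})\big).
\end{equation}
As $W_*''\le C(1+\tau)^{-5/2}$, the error is integrable in $\tau$. By \eqref{ident}, \eqref{invest} and Lemma \ref{lemm:W},
\[
\kappa+O(\eps)=\int_0^1\rho^dF\,dt=\frac{\eps^2}q\big(\sa+O(\eps)\big).
\]
This proves \eqref{law}.

Next let $H_\eps(\xi)=q^{-1}h(x_*+q\xi/\eps)$. By \eqref{hder}, on bounded ranges of $H_\eps$,
\[
H_\eps'=\sqrt{2W(\tau)}\,\big(1+O(\eps^2)\big),\qquad \tau=\frac{H_\eps-1}{1-q},\qquad H_\eps(0)=2 .
\]
Separation of variables and \eqref{WWstar} show that $H_\eps\to H$ locally uniformly.

Finally let $B=0$. Then $V=\rho+\cG(F-\cE)$, and $|\cE|\le C\eps^3\jt^{-2}$ by \eqref{Ebound}. Using \eqref{Green} and \eqref{Finner},
\[
V'(0)=1+\int_0^1\frac{1-\rho^d}d\,(F-\cE)\,d\rho=1+\eps^2\int_0^\infty\tau W_*''\,d\tau+O(\eps^3|\log\eps|).
\]
The curvature at the tip is $d\,V'(0)/(1-q)$, and $q=\sa\eps^2+O(\eps^3)$. Lemma \ref{lemm:W} now gives \eqref{tip}.
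\end{proof}

\begin{proof}[Proof of uniqueness in Theorem \ref{theo:exist}]
Consider a traveling meniscus with $K$-admissible surface and $|u|\le K$. By \eqref{far} its flux is $Q$, so its flow is the one in Proposition \ref{prop:flow}. Hence its surface solves \eqref{reduced}. It suffices to show that two $K$-admissible solutions $(q_i,V_i)$ of \eqref{reduced} have distance $\fd=0$. We write $Y=V_1-V_2$, and attach the index $i$ to the quantities associated with $(q_i,V_i)$.

{\it Step 1.} The outer estimate. By the formula for $F$ and \eqref{Econtr},
\[
|F_1-F_2|\le C\fd\eps^3\jt^{-5/2},\qquad |\cE_1-\cE_2|\le C\fd\eps^2\jt^{-3/2}.
\]
Since $g_\eps$ is nondecreasing, Lemma \ref{lemm:D}(i) applies. Between $V_1$ and $V_2$ we have $g_\eps'\le C\jt^{-3/2}$. Hence
\begin{equation}\label{outer}
|Y|\le C\fd\eps^2,\qquad |g_\eps(V_1)-g_\eps(V_2)|\le C\fd\eps^2\jt^{-3/2}.
\end{equation}
As $Y(1)=Y'(1)=0$, \eqref{first} then yields
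\begin{equation}\label{mass}
\Big|\int_0^1\rho^d(F_1-F_2)\,dt\Big|\le C\fd\eps .
\end{equation}

{\it Step 2.} The inner estimate. Let $0<\tau\le1/\max(q_1,q_2)$. From \eqref{S} and Step 1, $|S_1-S_2|\le C\fd\jt^{-1/2}$. Also $|q_1/q_2-1|\le C\fd$ and $|t\p_t\log Z_i|\le C$. It follows that
\[
|\mathcal R_1-\mathcal R_2|\le C\fd\eps\,\tau^2(1+\tau)^{-1/2},\qquad |\log W_1-\log W_2|\le C\fd .
\]
Hence the two values of $\log W_i-\log\cT W_i=\log(1+\mathcal R_i/\cT W_i)$ differ by at most $C\fd\eps\sqrt{1+\tau}$. By \eqref{Thompson},
\begin{equation}\label{innerdiff}
|\log W_1(\tau)-\log W_2(\tau)|\le C\fd\eps\sqrt{1+\tau}.
\end{equation}
Now $\int_0^1\rho^dF_i\,dt=\eps^2I_i/q_i$, where
\[
I_i=\int_0^{1/q_i}\frac{(1-q_i\tau)^{d+1}\,\tau}{(1+\tau)^3\sqrt{2W_i}}\,d\tau\asymp1 .
\]
By \eqref{innerdiff}, $|I_1-I_2|\le C\fd\eps$. So \eqref{mass} gives
\begin{equation}\label{qdiff}
\eps^{-2}|q_1-q_2|\le C\fd\eps .
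\end{equation}

{\it Step 3.} Conclusion. For $t\le\eps^{4/3}$, \eqref{innerdiff} and \eqref{qdiff} give $|\log Z_1-\log Z_2|\le C\fd\eps^{2/3}$. For $t\ge\eps^{4/3}$ the same bound follows from \eqref{outer}. Thus
\[
|Y|\le C\fd\eps^{2/3}\,t^2/\jt .
\]
Together with \eqref{qdiff}, this improves the bound on $F_1-F_2$ by the factor $\eps^{2/3}$. Therefore
\[
|\cD Y|\le C\fd\eps^{2/3}\cdot\eps\jt^{-3/2}.
\]
We integrate by means of \eqref{first}, starting from $\rho=1$ when $\rho\ge1/2$. This gives $|Y'|\le C\fd\eps^{2/3}t/\jt$. These bounds, with \eqref{lip} and \eqref{Econtr}, imply
\[
\|\cD Y\|_\rho\le C\fd\eps^{2/3}\jt^{-1}.
\]
By Lemma \ref{lemm:D}(ii), $\|Y''\|_\rho$ obeys the same bound. Altogether $\fd\le C\eps^{2/3}\fd$, and so $\fd=0$ for small $\eps$.
\end{proof}

\end{document}
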